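\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Hyperfinite subfactors of small index]{A continuum of indices of irreducible hyperfinite subfactors near $16/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the hyperfinite ${\rm II}_1$ factor has irreducible subfactors for continuum many indices in every right neighborhood of $16/3$. Their bimodules form the category of even representations of a free orthogonal quantum group. Uncountably many indices were previously known only above $16$.
\end{abstract}

\maketitle

We begin by recalling how the Temperley-Lieb algebras arise from quantum groups. For $F\in GL(N)$ with $F\bar F=\pm1$, the algebra $A_o(F)$ of \cite{vwa} is generated by the entries of a universal unitary matrix $u=F\bar uF^{-1}$. Banica proved in \cite{ban} that its fusion rules are those of $SU(2)$, and that the commutants of the tensor powers of $u$ are the Temperley-Lieb algebras of index $\beta(F)=Tr(F^*F)^2$. Every number $\beta\geq4$ occurs in this way.

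The same algebras lie in the higher relative commutants of any subfactor of index $\beta$. When these commutants contain nothing else, we speak of a Temperley-Lieb subfactor. Such a subfactor is irreducible. Jones' problem \cite[Problem 1]{jon} asks for the set $\mathcal C(R)$ of indices of irreducible subfactors of the hyperfinite ${\rm II}_1$ factor $R$. Popa's conjecture \cite{po2} predicts that all these indices are square norms of graphs. The set of such norms is countable below $2+\sqrt5$, and contains $[2+\sqrt5,\infty)$. The existence results are as follows:

\medskip

{\bf Large index.} It was recently shown in \cite{hal} that $\mathcal C(R)$ contains $[16,\infty)$. Bisch and Nicoara \cite{bni} obtain Temperley-Lieb subfactors at every index $\geq20$.

\medskip

{\bf Small index.} Between $4$ and $16$ there are the values found by Ocneanu and by Haagerup and Schou \cite{sch}, the value $9/2$ of Bisch \cite{bis}, and Temperley-Lieb subfactors at the integers \cite{kit} and at Stojanovic's values $16/3$, $25/4$, $36/5$, $64/7$ (see \cite{npo}). Further examples are surveyed in \cite{kit}. To our knowledge, only countably many values have been obtained in this range.

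\medskip

Our main result is the following:

\begin{theorem}
Let $m\geq4$ be an integer, let $\lambda_m=m^2/(m-1)$, and let $\varepsilon>0$. For continuum many $\lambda\in(\lambda_m,\lambda_m+\varepsilon)$, the factor $R$ has a Temperley-Lieb subfactor of index $\lambda$. In particular, $\mathcal C(R)$ contains transcendental numbers arbitrarily close to $\lambda_4=16/3$.
\end{theorem}

Thus the first condensation point of $\mathcal C(R)$, which is at least $2+\sqrt5\simeq4.24$ if Popa's conjecture holds, is at most $16/3\simeq5.33$. We do not reach $2+\sqrt5$, and we do not obtain intervals below $16$.

The proof follows the method of biunitary connections and commuting squares \cite{ghj}, \cite{sch}, on infinite trees of the type considered by Shearer \cite{she}. The connections have coefficients in an ultrapower of $R$, and are built by a recursion running from the far end of the tree towards its root. No result from \cite{hal} or \cite{bni} is used.

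\medskip

{\bf The graphs.} Fix $m\geq4$, and an infinite set $S=\{s_1<s_2<\ldots\}$ of integers, with $s_1\geq3$ and $s_{i+1}-s_i>s_1$ for all $i$. Put $r_0=m$, $r_a=1$ for $a\in S$, and $r_a=0$ otherwise. We define a bipartite tree $\Gamma$ with even vertices $0,1,2,\ldots$ and with two kinds of odd vertices:

-- for each $a$ there is a {\em link} joining $a$ to $a+1$, denoted $a^+$ or $(a+1)^-$;

-- for each $a$ there are $r_a$ {\em leaves}, joined to $a$ only.

We use the letters $a,b$ for even vertices, and $c,d$ for odd ones. For $L=s_i-1$, let $\Gamma_L$ be the finite tree formed by $0,\ldots,L$, their leaves, and the links between them. A system of {\em weights} of index $\lambda$, on $\Gamma$ or on $\Gamma_L$, consists of positive numbers $x_a,w_c$ satisfying:
$$w_c=\sum_{a\sim c}x_a,\qquad \sum_{c\sim a}w_c=\lambda x_a$$

In terms of $\rho_a=x_{a+1}/x_a$, with the convention $\rho_L=-1$ on $\Gamma_L$, these equations read:
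$$\lambda=m+1+\rho_0,\qquad \rho_{a-1}=\frac{1}{\lambda-2-r_a-\rho_a}\quad(a\geq1)\leqno(1)$$

We give $\Gamma_L$ its Perron-Frobenius weights, of index $\|\Gamma_L\|^2$.

\begin{lemma}
For $L$ large, the weights of $\Gamma_L$ satisfy $\lambda\geq5.33$ and $\rho_a\leq0.51$ for all $a$. Moreover $\rho_a\leq\rho_0\leq0.34$ for $a\in S$.
\end{lemma}

\begin{proof}
If we remove the leaves at $S$ from $\Gamma$, then $x_a=(m-1)^{-a}$ gives square summable weights of index $\lambda_m$. Hence $\|\Gamma_L\|^2\to\|\Gamma\|^2\geq\lambda_m\geq16/3$, and the first bound follows.

Since $S$ contains no consecutive integers, a downward induction using (1) gives $\rho_a\leq0.36$ if $r_{a+1}=0$, and $\rho_a\leq0.51$ if $r_{a+1}=1$. As $r_1=r_2=0$, we get $\rho_0\leq(3.33-0.36)^{-1}<0.34$.

Finally, let $s=s_1$ and let $a\in S$, $a<L$. Then $a+s\leq L$ and $r_{a+s}=0$, while $r_s=1$. Thus (1) gives $\rho_{a+s-1}<\rho_{s-1}$. Applying $s-1$ times the increasing map $t\mapsto(\lambda-2-t)^{-1}$, we obtain $\rho_a<\rho_0$.
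\end{proof}

\begin{proposition}
The tree $\Gamma$ has weights of index $\lambda(S)=\|\Gamma\|^2$, with $\sum x_a^2=1$ and $\rho_a\leq0.51$, which are a pointwise limit of weights of trees $\Gamma_L$. The map $S\mapsto\lambda(S)$ is injective. We have $\lambda(S)\geq\lambda_m$, and $\lambda(S)\to\lambda_m$ as $s_1\to\infty$, uniformly in $s_2,s_3,\ldots$
\end{proposition}

\begin{proof}
Choose a subsequence of the $L$ along which every $\rho_a$ converges. The limits satisfy (1) and lie in $[\lambda(S)^{-1},0.51]$, so the corresponding weights are square summable.

Since $0<\rho_a<1$ and $r_a\in\mathbb N$, the equations (1) recover $\rho_0$, and then successively all the pairs $(r_a,\rho_a)$, from $\lambda$. This proves the injectivity.

The bound $\lambda(S)\geq\lambda_m$ was seen above. It gives $\rho_0\leq\varphi^{s_1-1}(0.51)$, where $\varphi(t)=(\lambda_m-2-t)^{-1}$. These iterates tend to $(m-1)^{-1}$, and we have $\lambda_m=m+1+(m-1)^{-1}$.
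\end{proof}

{\bf The connections.} Given a ${\rm II}_1$ factor $P$, by a module we mean a right Hilbert $P$-module of finite dimension. Maps between modules are bounded and $P$-linear, and traces are normalized by $Tr(1_V)=\dim V$. We will use two elementary facts. First, two maps $y,y':W\to V$ with $y^*y=y'^*y'$ differ by a unitary of $V$. Second, a positive operator on $V$ can be written $yy^*$ with $y:W\to V$ as soon as its rank is at most $\dim W$.

We take $P=R^\omega$, for a free ultrafilter $\omega$ on $\mathbb N$. Then the usual diagonal argument is available: a countable system of tracial equations in bounded matrices over $P$ has a solution, provided that its finite subsystems have arbitrarily good approximate solutions.

A {\em symmetric connection} on one of our weighted trees consists of modules $V_{ab}=V_{ba}$ of dimension $x_ax_b$, modules $V_{cd}=V_{dc}$, possibly zero, and maps
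$$y^{ab}_{cd}=y^{ba}_{dc}:V_{cd}\to V_{ab}\qquad(c\sim a,\ d\sim b)$$
such that all the following matrices are unitary:
$$U_{cb}=\Big(\sqrt{x_a/w_c}\ y^{ab}_{cd}\Big)_{a\sim c,\,d\sim b}:\ \bigoplus_{d\sim b}V_{cd}\to\bigoplus_{a\sim c}V_{ab}$$

In particular, for $a,a'\sim c$ we have:
$$\sum_{d\sim b}y^{ab}_{cd}(y^{a'b}_{cd})^*=\delta_{aa'}\,w_c/x_a\leqno(2)$$

By symmetry there is a second family of unitaries $U_{da}$, made of the same blocks, partially transposed. This is the analogue for graphs of the unitarity of $u$ and $F\bar uF^{-1}$.

Only one step of our recursion is delicate. It relies on the following result, whose proof uses a rank reduction in the spirit of \cite{bar}:

\begin{lemma}
Put $\rho=0.34$. Let $\Pi$ be a projection on a module $V$, and let $v_i:W_i\to V$, $i=1,2$, and $v:W\to V$ be isometries such that:
$$(1-\rho^2)\Pi+v_1v_1^*+v_2v_2^*\leq1+\rho,\qquad(1-\rho^2)\Pi+vv^*\leq1+\rho$$
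$$\dim W_1+\dim W_2\leq2\dim W,\qquad\tfrac52\dim W\leq\dim\ker\Pi$$
Then there is a unitary $U$ of $V$ with $U\Pi=\Pi$ and $v_1^*(1-Uvv^*U^*)v_2=0$.
\end{lemma}

\begin{proof}
We may assume $\dim W_1\leq\dim W_2$, so that $\dim W_1\leq\dim W$. Put $\Phi=(v_1\ v_2)$, $G=\Phi^*\Phi$ and $g=v_1^*v_2$. The first hypothesis reads $\Phi\Phi^*\leq(1+\rho)(1-\Pi+\rho\Pi)$, and gives $\Phi^*(1-\Pi+\rho^{-1}\Pi)\Phi\leq1+\rho$. The same holds for $v$. Therefore:
$$\|g\|\leq\rho,\qquad\Phi^*\Pi\Phi\leq\frac{\rho}{1-\rho}(1+\rho-G),\qquad v^*\Pi v\leq\frac{\rho^2}{1-\rho}$$

For a map $f=\binom{f_1}{f_2}:W\to W_1\oplus W_2$, set:
$$D(f)=\begin{pmatrix}G&f\\ f^*&1\end{pmatrix}-(\Phi\ v)^*\,\Pi\,(\Phi\ v)$$

We call $f$ admissible if $f_1f_2^*=g$ and $D(f)\geq0$. Let us show that such maps exist. The inequality $\|\xi+\eta\|^2\leq\frac74\|\xi\|^2+\frac73\|\eta\|^2$ and the above bounds give:
$$D(f)\geq\begin{pmatrix}1.91\,G-1.22&f\\ f^*&0.59\end{pmatrix}$$

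By polar decomposition we can embed $W_1$ in $W_2$ in such a way that $g$ equals $t=(gg^*)^{1/2}$ on $W_1$, and vanishes on its complement. Embed also $W_1$ in $W$, and take $f_1=f_2=t^{1/2}$ on $W_1$, and $0$ on its complement. Then $f_1f_2^*=g$. Splitting $W_1\oplus W_1$ into antisymmetric and symmetric parts, we see that the last matrix is the direct sum of the scalars $0.69$ and $0.59$, and of:
$$0.69-1.91\,t,\qquad\begin{pmatrix}0.69+1.91\,t&\sqrt{2t}\\ \sqrt{2t}&0.59\end{pmatrix}$$
Both are positive, because $0\leq t\leq0.34$. Thus this $f$ is admissible.

The admissible maps form a bounded set, so by the diagonal argument one of them maximizes $Tr(f^*f)$. We claim that $D=D(f)$ then has rank at most $\frac52\dim W$.

Suppose not. Then, for $\eta>0$ small, the spectral subspace $Z$ of $D$ for $[0,\eta)$ has dimension less than $\dim W_1+\dim W_2-\frac32\dim W$. In particular $\dim Z<\frac12\dim W$ and $\dim Z<\dim W_2$. Let $Z_1,Z_2,Z_W$ be the projections of $Z$ on $W_1,W_2,W$. The orthogonal complements in $W$ of $Z_W+f_2^*Z_2$ and of $Z_W+f_1^*Z_1$ are both nonzero. Hence there is a nonzero partial isometry $h$ of $W$ with initial space in the first complement and final space in the second one. Taking $h$ of small enough rank, we may choose these two spaces orthogonal, so that $h^2=0$.

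If $f_1h\neq0$, put $e=\binom{f_1h}{-f_2h^*}$. If $f_1h=0$, put $e=\binom{0}{k}$, where $k\neq0$ is supported on the final space of $h$ and has range in $W_2\ominus Z_2$. In both cases $e\neq0$, and for every real $\theta$ we have:
$$(f_1+\theta e_1)(f_2+\theta e_2)^*=g$$
Moreover the self-adjoint operator $D(f+e)-D(f)$ vanishes on $Z$, while $D\geq\eta$ on $Z^\perp$. So $f\pm\theta e$ are both admissible for small $\theta$. By the parallelogram law this contradicts maximality, and the claim follows.

We can therefore write $D=(\Psi\ z)^*(\Psi\ z)$, where $\Psi,z$ take values in $\ker\Pi$. The diagonal blocks of $D$ are $\Phi^*(1-\Pi)\Phi$ and $v^*(1-\Pi)v$. So, after applying a unitary of $\ker\Pi$, we may assume $\Psi=(1-\Pi)\Phi$, and there is a unitary $U$ with $U\Pi=\Pi$ and $U(1-\Pi)v=z$. Then $\Phi^*Uv=\Phi^*\Pi v+\Psi^*z=f$, and so $v_1^*(1-Uvv^*U^*)v_2=g-f_1f_2^*=0$.
\end{proof}

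We can now carry out the recursion:

\begin{proposition}
For $L$ large, $\Gamma_L$ has a symmetric connection over $R^\omega$, such that $Tr((y^{ab}_{cd})^*y^{ab}_{cd})=w_cw_d/\lambda$ whenever $c,d$ are links.
\end{proposition}

\begin{proof}
For fixed $(a,b)$ we arrange the maps $y_{cd}=y^{ab}_{cd}$ in a {\em table}, with rows $c\sim a$ and columns $d\sim b$. Put $A_{cd}=y_{cd}y_{cd}^*$, $\kappa_c=w_c/x_a$ and $\kappa'_d=w_d/x_b$, and let $tr$ be the normalized trace on $V_{ab}$. We have $\kappa_{a^+}=1+\rho_a$, $\kappa_{a^-}=1+\rho_{a-1}^{-1}$, and $\kappa_c=1$ for a leaf. Also $\sum\kappa_c=\sum\kappa'_d=\lambda$.

We construct the tables with $a\geq b$ by downward induction on $a+b$. The other tables are their transposes, and the tables $(a,a)$ will be symmetric. We require:
\begin{enumerate}
\item[(i)] $\sum_dA_{cd}=\kappa_c$ for each row, and $\sum_cA_{cd}=\kappa'_d$ for each column.

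\item[(ii)] If $c$ or $d$ is a leaf, then $y_{cd}$ is an isometry. If both are links, then $Tr(y_{cd}^*y_{cd})=\dim V_{cd}=w_cw_d/\lambda$.

\item[(iii)] If $Y$ and $Y'$ are the rows indexed by $a^+$ in the tables $(a,b)$ and $(a+1,b)$, viewed as maps defined on $\bigoplus_dV_{a^+d}$, then
$$Y^*Y-1=-\rho_a(Y'^*Y'-1)$$
and the same holds for columns, with $\rho_b$.
\end{enumerate}

These conditions give a connection. If $c$ is a leaf, the entries of $U_{cb}$ are isometries whose range projections sum to $1$. If $c$ is a link, then by (i) the two rows of $U_{cb}$ are coisometries, and by (iii) their initial projections sum to $1$.

\smallskip

{\em Step 1: the row $a^+$ and the column $b^+$.} Assume $a<L$. The row $Y'$ is already known, and $Y'Y'^*=1+\rho_a^{-1}$. Thus $1-\rho_a(Y'^*Y'-1)$ is $1+\rho_a$ times a projection. By (ii) the domain of $Y'$ has dimension $Tr(Y'^*Y')=(1+\rho_a^{-1})x_{a+1}x_b$, so this projection has rank $x_ax_b$. Hence there is a row $Y$ with values in $V_{ab}$ satisfying (iii) and $YY^*=1+\rho_a$. By the diagonal blocks of (iii), its entries inherit (ii). (This is the Naimark complement, familiar from the reflection functors of \cite{kro}.) If $b<L$, the column $b^+$ is obtained in the same way.

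If both exist, they each prescribe the entry $y=y_{a^+b^+}$. Let $y'$ be the entry with the same indices in the table $(a+1,b+1)$. Applying (iii) twice, we find for both prescriptions:
$$y^*y-1=\rho_a\rho_b(y'^*y'-1)\leqno(3)$$
So, after multiplying the column by a unitary of $V_{ab}$, they agree. We remain free to multiply the column by any unitary which is the identity on the range of $y$. When $a=b$ we simply take the column to be the transpose of the row.

The modules $V_{cd}$ needed for the remaining entries have not occurred so far. It is therefore enough to choose the remaining operators $A_{cd}$, subject to (i), such that they are projections when $c$ or $d$ is a leaf, and such that $A_{a^-b^-}$, if present, is positive and has trace $w_{a^-}w_{b^-}/\lambda$ at least equal to its rank.

\smallskip

{\em Step 2: the case $b\geq1$.} Each of $a,b$ has at most one leaf. By (i) and (ii), every entry known so far satisfies $tr(A_{cd})=\kappa_c\kappa'_d/\lambda$.

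If $a$ has a leaf $l$ and $b$ has a leaf $l'$, the projections $A_{lb^+}$ and $A_{a^+l'}$ have normalized traces at most $1.34/\lambda$. Since $2.68+1\leq\lambda$, we can choose a projection $A_{ll'}$ orthogonal to both, with $tr(A_{ll'})=1/\lambda$.

Next, we complete the row of the leaf of $a$ and the column of the leaf of $b$, whenever they exist, by the complementary projections. Put $t_a=\lambda-\kappa_{a^-}$ and $t_b=\lambda-\kappa'_{b^-}$. The two remaining conditions in (i) both amount to:
$$A_{a^-b^-}=\lambda-t_a-t_b+\sum_{c\neq a^-,\,d\neq b^-}A_{cd}$$

By Lemma 1 we have $t_a=r_a+1+\rho_a\leq2.34$, and likewise $t_b\leq2.34$. So this operator is positive. Its normalized trace is $(\lambda-t_a)(\lambda-t_b)/\lambda$, which is the required value, and is greater than $1$. When $a=b$ the resulting table is symmetric.

\smallskip

{\em Step 3: the case $a>b=0$.} The columns are indexed by the link $0^+$ and by the leaves $1,\ldots,m$ of the vertex $0$. Put $K_j=A_{a^+j}$, with $K_j=0$ if $a=L$. If $a\notin S$ we take $A_{a^-j}=1-K_j$.

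Now let $a\in S$, with leaf $l$. Put $\kappa=1+\rho_a$ and $\kappa'=1+\rho_0$, so that $\kappa\leq\kappa'\leq1.34$ by Lemma 1. Let $\Pi$ be the range projection of $y_{a^+0^+}$, and let $v_j=y_{a^+j}$ and $v=y_{l0^+}$. By (3) we have $A_{a^+0^+}\geq(1-0.34^2)\Pi$. By (i) and (ii) we have:
$$tr(\Pi)=\frac{\kappa\kappa'}{\lambda},\qquad tr(vv^*)=\frac{\kappa'}{\lambda},\qquad\sum_{j=1}^mtr(K_j)=\frac{m\kappa}{\lambda}$$

Number the leaves so that $K_1,K_2$ have the two smallest traces. Then Lemma 2 applies. Indeed, its operator inequalities follow from (i) for the row $a^+$ and the column $0^+$. Its dimension conditions follow from $\kappa\leq\kappa'$, and from:
$$\tfrac52\kappa'+\kappa\kappa'\leq3.84\cdot1.34<5.33\leq\lambda$$

After multiplying the column $0^+$ by the unitary so obtained, we have $v_1^*(1-vv^*)v_2=0$. Let $A_{l2}$ be the range projection of $(1-vv^*)v_1$, let $A_{l1}=1-vv^*-A_{l2}$, and let $A_{lj}=0$ for $j\geq3$. These projections sum to $1-vv^*$, and $A_{lj}K_j=0$ for all $j$. We can therefore set $A_{a^-j}=1-K_j-A_{lj}$.

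In both cases (i) holds for all the columns and for all the rows other than $a^-$. It then holds for the row $a^-$ too, because $\sum\kappa_c=\sum\kappa'_d$.

\smallskip

{\em Step 4: the case $a=b=0$.} By symmetry, $A_{0^+j}$ and $A_{j0^+}$ are the same projection $K_j$. We take $A_{ij}=\delta_{ij}(1-K_j)$ for $i,j=1,\ldots,m$, and this completes the construction.
\end{proof}

For fixed indices, the dimensions of the modules and the norms of the maps are bounded independently of $L$. Thus Proposition 1 and the diagonal argument give:

\begin{corollary}
The tree $\Gamma$ has a symmetric connection over $R^\omega$, with $y^{ab}_{cd}\neq0$ whenever $c,d$ are links.
\end{corollary}

{\bf The subfactors.} From now on we work on $\Gamma$, with $\lambda=\lambda(S)$ and $\sum x_a^2=1$. Choose $R$-modules $H_a$ of dimension $x_a$, put $H_c=\bigoplus_{a\sim c}H_a$, and consider the following inclusion of hyperfinite von Neumann algebras:
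$$A_0=\prod_aEnd(H_a)\ \subset\ A_1=\prod_cEnd(H_c)$$

We write the elements of $A_1$ as $T=(T^c_{aa'})$. The formula $\tau(T)=\lambda^{-1}\sum_cw_cTr(T^c)$ defines a tracial state, and the corresponding expectation onto $A_0$ is:
$$E(T)_a=\sum_{c\sim a}\frac{w_c}{\lambda x_a}\,T^c_{aa}$$

For $T\geq0$ the operator $T^c$ is dominated by the diagonal matrix with entries $(w_c/x_a)T^c_{aa}$, because $\sum_{a\sim c}x_a/w_c=1$. Hence $E(T)\geq T/\lambda$. Let $p_a$ be the minimal central projections of $A_0$. The relative commutant $A_0'\cap A_1$ is abelian, with minimal projections $p_{ac}$ indexed by the edges of $\Gamma$. We have $\tau(p_a)=x_a^2$ and $\tau(p_{ac})=x_aw_c/\lambda$.

\begin{lemma}
There are trace-preserving embeddings $\theta_n:A_1\to A_1$, with $\theta_n(A_0)\subset A_0$, such that $\|E\theta_n(T)-\theta_nE(T)\|_2\leq2^{-n}\|T\|$ for all $T$, and:
$$\lim_{n\to\infty}\tau(\theta_n(p_{ac})p_{bd})=\lambda^{-1}x_ax_b\,Tr((y^{ab}_{cd})^*y^{ab}_{cd})$$
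\end{lemma}

\begin{proof}
Projections over $R^\omega$ lift to sequences of projections over $R$ with the same trace, and partial isometries between them lift to partial isometries between the lifts. We lift in this way the modules from Corollary 1 and the unitaries $U_{da}$, and we define the maps $y^{ab}_{cd}$ over $R$ from the entries of the lifted $U_{da}$. We then have $R$-modules with the same dimensions as before, and exactly unitary matrices $U_{da}$. The symmetry of the maps is lost, but any finite number of the relations (2) can be made to hold with arbitrarily small errors in $\|\cdot\|_2$. The traces $Tr(y^*y)$ are approximated as well.

The module $H'_b=\bigoplus_aH_a\otimes V_{ab}$ over $R\bar\otimes R\simeq R$ has dimension $x_b$, so we can identify it with $H_b$. The $U_{da}$ identify $\bigoplus_cH_c\otimes V_{cd}$ with $H'_d=\bigoplus_{b\sim d}H'_b$. Letting $T\in A_1$ act by $\bigoplus_cT^c\otimes1$, we get an embedding $\theta:A_1\to A_1$. The block of $\theta(T)^d$ from $H_{a'}\otimes V_{a'b'}$ to $H_a\otimes V_{ab}$ is:
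$$\frac{\sqrt{x_bx_{b'}}}{w_d}\sum_cT^c_{aa'}\otimes y^{ab}_{cd}(y^{a'b'}_{cd})^*$$

This gives the formula for $\tau(\theta(p_{ac})p_{bd})$. For $T\in A_0$ we have $\theta(T)_b=\bigoplus_aT_a\otimes1$, so $\theta(A_0)\subset A_0$. Also, $\theta$ preserves the trace, because:
$$\sum_dw_d\dim V_{cd}=\sum_bx_b\sum_{d\sim b}\dim V_{cd}=\sum_bx_b^2w_c=w_c$$

Finally, the blocks of $\Delta=E\theta(T)-\theta E(T)$ on $H'_b$ are:
$$\lambda^{-1}\sum_cT^c_{aa'}\otimes\Big(\sum_{d\sim b}y^{ab}_{cd}(y^{a'b}_{cd})^*-\delta_{aa'}\frac{w_c}{x_a}\Big)$$

Let $q$ be the projection onto $\bigoplus_{a,b\leq k}H_a\otimes V_{ab}$, which has trace $(\sum_{a\leq k}x_a^2)^2$. For $\|T\|\leq1$ we have $\|\Delta-q\Delta q\|_2\leq4\|1-q\|_2$, and $q\Delta q$ involves only finitely many of the errors in (2). It remains to choose first $k$, and then the lifts.
\end{proof}

Let $M_0\subset M_1$ be the tracial inductive limit of $A_0\subset A_1$ along $\theta_1,\theta_2,\ldots$, and denote its $n$-th stage by $A_0^n\subset A_1^n$. Both limit algebras are hyperfinite, of type ${\rm II}_1$, with separable predual.

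\begin{proposition}
$M_0\subset M_1$ is an irreducible subfactor of index $\lambda$.
\end{proposition}

\begin{proof}
For $i=0,1$ consider the following tracial ultraproducts:
$$M_i\ \subset\ B_i=\prod\nolimits_\omega A_i^n\ \subset\ B_i^+=\prod\nolimits_\omega A_i^{n+1}\ \subset\ M_i^\omega$$

Since the central projections of $A_0^n$ and $A_1^n$ have traces independent of $n$, the inclusions $B_0\subset B_1$ and $B_0^+\subset B_1^+$ have the same form as $A_0\subset A_1$, with $R$ replaced by $R^\omega$. We denote their edge projections by $p_{ac}$ and $p^+_{bd}$.

Any $z\in M_0'\cap M_1$ commutes with $M_0^\omega$. So it can be written in two ways:
$$z=\sum z(a,c)p_{ac}=\sum z^+(b,d)p^+_{bd}$$
By Lemma 3, $y^{ab}_{cd}\neq0$ implies $p_{ac}p^+_{bd}\neq0$, and hence $z(a,c)=z^+(b,d)$. Take $b=1$, whose neighbors are the links $1^-$ and $1^+$. Corollary 1 shows that $z^+(1,1^-)=z^+(1,1^+)$. By (2), for every edge $(a,c)$ some $y^{a1}_{cd}$ is nonzero, so $z(a,c)$ equals this common value. Thus $M_0'\cap M_1=\mathbb C$, and in particular $M_0,M_1$ are factors.

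Let $E_n$ be the expectation of $A_1^n$ onto $A_0^n$. For $T\in A_1^n$ we have $E_k(T)\to E_{M_0}(T)$ as $k\to\infty$, and so Lemma 3 gives:
$$\|E_{M_0}(T)-E_n(T)\|_2\leq2^{1-n}\|T\|$$

Hence the expectation onto $M_0^\omega$ maps $B_1$ onto $B_0$. Also, the inequality $E_k(T)\geq T/\lambda$ for $T\geq0$ passes to the limit. Now recall from \cite{ppo} that the inverse of the index is the best constant in this inequality. We get $[M_1:M_0]\leq\lambda$. Conversely, for a leaf $c$ at $a$, the projection $p_{ac}\in M_1^\omega$ has expectation $p_a/\lambda$ onto $M_0^\omega$. Thus $[M_1:M_0]=[M_1^\omega:M_0^\omega]\geq\lambda$.
\end{proof}

As in \cite{ban}, the commutants will be identified by a dimension count. The use of long segments of the graph for this purpose is due to Nicoara and Popa \cite[Theorem 6.3]{npo}.

\begin{proof}(of Theorem 1) By Proposition 1 we can fix $s_1$ so large that $\lambda(S)<\lambda_m+\varepsilon$. There are continuum many sets $S$ with this first element and with unbounded gaps $s_{i+1}-s_i$, and their indices $\lambda(S)\geq\lambda_m$ are distinct. So it is enough to show that for such an $S$ the principal graph of $M_0\subset M_1$ is $A_\infty$.

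A Pimsner-Popa basis of $M_1$ over $M_0$ is also one for $M_1^\omega$ over $M_0^\omega$. Since the expectation onto $M_0^\omega$ maps $B_1$ onto $B_0$, it is a basis for $B_1$ over $B_0$ too. Thus the two commuting squares formed by $M_i\subset B_i\subset M_i^\omega$ are nondegenerate, and they extend to the Jones towers \cite{po1}. We obtain $M_k\subset B_k\subset M_k^\omega$, and so:
$$M_0'\cap M_k\subset B_0'\cap B_k$$

The tower of $B_0\subset B_1$ is given by the path model \cite{ghj}, \cite{sch}. In particular, the dimension of $p_a(B_0'\cap B_k)$ is the number of loops of length $2k$ at $a$ in $\Gamma$. For $z\in M_0'\cap M_k$ the expectation of $z$ onto $M_0^\omega$ is $\tau(z)$, so $\tau(zp_a)=\tau(z)\tau(p_a)$. Hence the morphism $z\mapsto zp_a$ is injective. Choosing $a$ in the middle of a long gap of $S$, we get:
$$\dim(M_0'\cap M_k)\leq\binom{2k}{k}$$

Thus the principal graph has norm at most $2$. It is infinite, because $\lambda>4$, and its root has degree one, by irreducibility. It must therefore be $A_\infty$ or $D_\infty$ (see \cite{ghj}).

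In the second case, $M_0'\cap M_2$ contains two orthogonal projections of trace $1/\lambda$. Let $p$ be their sum. We have $p_1(B_0'\cap B_2)\simeq\mathbb C\oplus M_2(\mathbb C)\oplus\mathbb C$, the summands corresponding to the endpoints $0,1,2$ of the paths of length two starting at $1$. Their minimal projections have traces $x_1x_0/\lambda$, $x_1^2/\lambda$ and $x_1x_2/\lambda$. Since $x_0>x_1>x_2$, each of our two projections cuts down to a minimal projection of the middle summand. So $pp_1$ is the unit of that summand, and $\tau(p\,p_{1c})=x_1^2/\lambda$ for both links $c\sim1$.

On the other hand $E_{M_1}(p)$ is a scalar, by irreducibility, so $\tau(p\,p_{1c})=\tau(p)x_1w_c/\lambda$. This gives $w_{1^-}=w_{1^+}$, that is, $x_0=x_2$, a contradiction. Hence the principal graph is $A_\infty$, and the higher relative commutants are the Temperley-Lieb algebras.
\end{proof}

\medskip

{\bf Remarks.} (1) The gaps of $S$ were assumed unbounded only in the last proof. By Proposition 3, every number $\lambda(S)$ belongs to $\mathcal C(R)$.

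(2) At $m=3$ the indices are close to $9/2$, and the ratios $\rho_a$ with $a\in S$ are close to $1/2$. Our estimates in Step 2 and in Lemma 2 both fail there. We do not know whether $\mathcal C(R)\cap(4,16/3)$ is uncountable.

\medskip

We conclude with the form that Theorem 1 takes for quantum groups. A representation of $A_o(F)$ is called even if it is contained in a sum of even tensor powers of $u$.

\begin{theorem}
If $\beta(F)$ is one of the indices constructed in Theorem 1, then there is a fully faithful unitary tensor functor from the category of even representations of $A_o(F)$ to that of bifinite $R$-bimodules. This applies in particular to $S_\mu U(2)$, for continuum many $\mu$ in every neighborhood of $1/\sqrt3$.
\end{theorem}

\begin{proof}
By \cite{ban}, the even powers of $u$ and their intertwiners form the even Temperley-Lieb category of index $\beta(F)$. By Theorem 1, so do the tensor powers of the $M_0$-bimodule $L^2(M_1)$, and $M_0\simeq R$. The resulting functor extends to subobjects and direct sums. For $S_\mu U(2)$ we have $\beta=(\mu+\mu^{-1})^2$, which equals $16/3$ at $\mu=1/\sqrt3$.
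\end{proof}

\begin{thebibliography}{99}

\bibitem{ban}T. Banica, Th\'eorie des repr\'esentations du groupe quantique compact libre $O(n)$, {\em C. R. Acad. Sci. Paris} {\bf 322} (1996), 241--244.

\bibitem{bar}A. Barvinok, Problems of distance geometry and convex properties of quadratic maps, {\em Discrete Comput. Geom.} {\bf 13} (1995), 189--202.

\bibitem{bis}D. Bisch, An example of an irreducible subfactor of the hyperfinite ${\rm II}_1$ factor with rational, noninteger index, {\em J. Reine Angew. Math.} {\bf 455} (1994), 21--34.

\bibitem{bni}D. Bisch and R. Nicoara, Nonisomorphic hyperfinite subfactors with the same Jones index and $A_\infty$ principal graphs, arXiv:2612.45099.

\bibitem{ghj}F. Goodman, P. de la Harpe and V.F.R. Jones, {\em Coxeter graphs and towers of algebras}, Springer (1989).

\bibitem{hal}A half-line of indices of irreducible subfactors of the hyperfinite ${\rm II}_1$ factor, preprint, arXiv:2612.20589.

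\bibitem{jon}V.F.R. Jones, Index for subfactors, {\em Invent. Math.} {\bf 72} (1983), 1--25.

\bibitem{kit}K. Kitamura, Classifiable $C^*$-algebras have quantum symmetries, arXiv:2609.16999.

\bibitem{kro}S.A. Kruglyak and A.V. Roiter, Locally scalar graph representations in the category of Hilbert spaces, {\em Funct. Anal. Appl.} {\bf 39} (2005), 91--105.

\bibitem{npo}R. Nicoara and S. Popa, Rigidity phenomena for weighted graphs of commuting-square subfactors, arXiv:2612.02129.

\bibitem{ppo}M. Pimsner and S. Popa, Entropy and index for subfactors, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986), 57--106.

\bibitem{po1}S. Popa, Classification of amenable subfactors of type II, {\em Acta Math.} {\bf 172} (1994), 163--255.

\bibitem{po2}S. Popa, $W^*$-representations of subfactors and restrictions on the Jones index, {\em Enseign. Math.} {\bf 69} (2023), 149--215.

\bibitem{sch}J.K. Schou, Commuting squares and index for subfactors, thesis, arXiv:1304.5907.

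\bibitem{she}J.B. Shearer, On the distribution of the maximum eigenvalue of graphs, {\em Linear Algebra Appl.} {\bf 114/115} (1989), 17--20.

\bibitem{vwa}A. Van Daele and S. Wang, Universal quantum groups, {\em Internat. J. Math.} {\bf 7} (1996), 255--263.

\end{thebibliography}

\end{document}
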